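\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\A}{\mathtt{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\mb}[1]{\mathbf{#1}}
\newcommand{\st}{\,:\,}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\shent}{H}
\DeclareMathOperator{\h}{h}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\|}{\|}

\newtheorem{lemma}{Lemma}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\title{Good models over every sofic approximation,\\ beyond factors of iid}
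\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every nonamenable countable group we construct a mixing process which has exponentially many good models over every sofic approximation, but which is not a weak limit of factors of iid. On the $d$-regular tree with $d\geq 7$ there is a Gibbs measure for a nearest-neighbor interaction which is not such a limit and still has good models on all graphs of large girth.

We also prove that the Bernoulli graphing of the $d$-regular tree is not a local-global limit of finite graphs, for any $d\geq 3$.
\end{abstract}

\section{Introduction, main results}

Fix a countably infinite group $\Gamma$ with identity $e$, and a finite alphabet $\A$. Our notation follows \cite{shr21}. The shift on $\A^\Gamma$ is $(\beta\mb{x})(\gamma)=\mb{x}(\gamma\beta)$, and $\Prob^\Gamma(\A^\Gamma)$ is the space of invariant probability measures with the weak topology.

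A \emph{sofic approximation} $\Sigma$ is a sequence of maps $\sigma_n\colon\Gamma\to\Sym(V_n)$, with $V_n$ finite, such that for all $\beta\in\Gamma$ and $\gamma\in\Gamma$ the proportion of $v\in V_n$ with $\sigma_n^\beta\sigma_n^\gamma v=\sigma_n^{\beta\gamma}v$ tends to $1$, and for $\gamma\neq e$ the proportion fixed by $\sigma_n^\gamma$ tends to $0$. A labeling $\mb{x}\in\A^{V}$ has pullback names and empirical distribution
\[
 \Pi_v^\sigma\mb{x}=\big(\mb{x}(\sigma^\gamma v)\big)_{\gamma\in\Gamma},
 \qquad
 P^\sigma_{\mb{x}}=\frac1{\abs V}\sum_{v\in V}\delta_{\Pi_v^\sigma\mb{x}} .
\]
If $\calO$ is a neighborhood of $\mu$ in $\Prob(\A^\Gamma)$, the labelings with $P^\sigma_{\mb{x}}\in\calO$ are the \emph{good models} for $\mu$ at accuracy $\calO$. They form a set $\Omega(\sigma,\calO)$, and Bowen's sofic entropy \cite{bow10} is
\[
 \h_\Sigma(\mu)=\inf_{\calO\ni\mu}\limsup_{n\to\infty}\frac1{\abs{V_n}}\log\abs{\Omega(\sigma_n,\calO)} .
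\]
It equals $-\infty$ when good models eventually fail to exist. Whether they exist usually depends on $\Sigma$. Call $\mu$ \emph{universal} if $\h_\Sigma(\mu)>-\infty$ for every sofic approximation $\Sigma$.

There is one standard source of universal measures. Put independent random labels on $V_n$ and apply the same local rule at each vertex. This produces good models, over any $\Sigma$, for any weak limit of factors of iid. Running Glauber dynamics for a bounded time from a product measure is a rule of this kind. Two questions arise.
\begin{enumerate}
\item Is every universal measure a weak limit of factors of iid?
\item Is there a single sofic approximation over which only weak limits of factors of iid have good models?
\end{enumerate}
A positive answer to the second would imply a positive answer to the first. The second asks whether the Bernoulli shift, which is the least free action for weak containment \cite{aw13}, is a local-global limit of finite graphs.

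Shriver \cite{shr21} used Glauber dynamics to study good models for Gibbs measures over arbitrary sofic approximations. He proved that they are metastable and that maximal-entropy joinings are Gibbs. For his main example, the free-boundary Ising state on a regular tree, the first question is now understood. Beyond the reconstruction threshold this state has no good models on a random regular graph \cite{shr23}, and up to the threshold it is a factor of iid \cite{oai26}. So it is universal exactly when a local rule produces it.

Our first result is that both answers are negative for every nonamenable sofic group.

\begin{mainthm}\label{thm:A}
Let $\Gamma$ be a nonamenable countable group and let $\varepsilon>0$. There are a finite alphabet $\A$, a mixing measure $\mu\in\Prob^\Gamma(\A^\Gamma)$, a constant $h>0$, and a set $E\subset\A^\Gamma$ depending on finitely many coordinates, with these properties.
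\begin{enumerate}
\item[(a)] For every sofic approximation and every neighborhood $\calO\ni\mu$, we have $\abs{\Omega(\sigma_n,\calO)}\geq\exp(h\abs{V_n})$ for all large $n$.
\item[(b)] $\mu(E)\geq1-\varepsilon$, whereas $\nu(E)\leq\varepsilon$ for every factor of iid $\nu$.
\end{enumerate}
\end{mainthm}

So there is a local condition which every good finite approximation to $\Gamma$ can satisfy at nearly all sites, and which every local rule violates at nearly all sites. We record two consequences.

\begin{cor}\label{cor:amenable}
For an infinite sofic group $\Gamma$, the following are equivalent.
\begin{enumerate}
\item[(i)] $\Gamma$ is amenable.
\item[(ii)] For some sofic approximation $\Sigma$, every finite-alphabet invariant measure with $\h_\Sigma(\mu)>-\infty$ is a weak limit of factors of iid.
\item[(iii)] Every universal measure is a weak limit of factors of iid.
\end{enumerate}
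\end{cor}

\begin{cor}\label{cor:glauber}
Let $\Gamma$ be nonamenable and $\varepsilon>0$. There are a finite-range interaction, with energy per site in $[0,1]$, and a number $\beta_0$, such that the following hold over every sofic approximation.
\begin{enumerate}
\item[(i)] At inverse temperatures $\beta\geq\beta_0$, the mean energy per site of the finite Gibbs measure is at most $2\varepsilon+o(1)$.
\item[(ii)] Glauber dynamics started from iid spins has mean energy per site at least $1-\varepsilon-o(1)$ at every fixed time, under any temperature schedule.
\end{enumerate}
\end{cor}

On the $d$-regular tree $T_d$ the example can be a Markov chain with no hard constraints. It is then invariant under all automorphisms, and its models need no edge labels.

\begin{mainthm}\label{thm:B}
Let $d\geq7$. There is a reversible transition matrix with strictly positive entries whose stationary Markov chain on $T_d$ has good models on every sequence of finite graphs converging locally to $T_d$, and is not a weak limit of factors of iid.
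\end{mainthm}

Such a chain is a Gibbs measure for a nearest-neighbor interaction. Its good models exist on every graph of large girth, but its Glauber dynamics on the tree, started from iid spins, stays a fixed distance from it forever.

Our last result answers the second question for unlabeled trees of every degree.

\begin{mainthm}\label{thm:C}
Let $d\geq3$. No sequence of finite graphs converges local-globally to the Bernoulli graphing of $T_d$.
\end{mainthm}

Hatami, Lov\'asz and Szegedy \cite{hls14} introduced local-global convergence and asked which graphings are limits of finite graphs. They conjectured that random regular graphs converge to the Bernoulli graphing of the tree. Gamarnik and Sudan \cite{gs17} refuted this for large $d$, but their argument concerns only the random graph. Kun and Thom \cite{kt19} used property (T) to construct graphings which are not local-global limits, and others come from the failure of the Aldous--Lyons conjecture \cite{bclv24,bcv25}. These results do not decide the case of a tree, which to our knowledge has remained open. \\

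The models in Theorems \ref{thm:A} and \ref{thm:B} are solutions of sparse linear systems over a finite field, with more unknowns than equations. We give the equations independent random coefficients. This randomness makes the local statistics of a random solution independent of the global structure of the graph, however the graph was chosen. It also creates a difficulty: a local rule could choose a solution first and fit the coefficients to it. We prevent this by recording many solutions of the same system at once. The resulting labels are rigid, in that two valid labelings cannot differ on a sparse set. A factor of iid, on the other hand, has self-joinings at every small distance from the diagonal.

Several ingredients come from earlier work. The path of self-joinings is the overlap-gap argument of Gamarnik and Sudan \cite{gs17}; see also \cite{rv17}. The passage from local distance and a spectral gap to global rigidity is the one used for Tanner codes by Sipser and Spielman \cite{ss96}. Linear systems on graphs with generic multipliers on the edges appear in Friedman's work on sheaves \cite{fri15}, and linear maps with more unknowns than equations are used to characterize amenability in \cite{bk19}. The closest earlier result is due to Austin, Bowen and Shriver \cite{abs23}, who use parity-check codes to construct a Markov process whose model spaces shatter over most members of a random family of sofic approximations. The new point here is that one rigid process has good models over all of them.

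Our models can be found by Gaussian elimination, so nothing here is a lower bound for general algorithms. We leave open whether an $\Aut(T_d)$-invariant universal measure outside the closure of the factors of iid exists for $3\leq d\leq6$. Theorem \ref{thm:A} does provide one for the edge-colored tree.

\subsection{Overview}
Section \ref{sec:defs} collects definitions and three standard facts about factors of iid. Section \ref{sec:linear} shows that random linear systems have locally determined solution statistics on all graphs of bounded degree. Section \ref{sec:groups} proves Theorem \ref{thm:A} and its corollaries, Section \ref{sec:gibbs} proves Theorem \ref{thm:B}, and Section \ref{sec:localglobal} proves Theorem \ref{thm:C}.

\section{Definitions}\label{sec:defs}

\subsection{Factors of iid}

A \emph{factor of iid} on $\Gamma$ is a process $\mb{x}(\gamma)=\phi(\gamma\omega)$, where $\omega\in[0,1]^\Gamma$ has independent uniform coordinates and $\phi\colon[0,1]^\Gamma\to\A$ is measurable. On $T_d$, with root $o$, it is the image of iid vertex labels under a measurable $\Aut(T_d)$-equivariant map. We use the same name for the law of $\mb{x}$.

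For $t\in[0,1]$, obtain $\omega^t$ from $\omega$ by resampling each coordinate independently with probability $t$. Let $\mb{x}^t$ be the process computed from $\omega^t$. The next lemma holds on $\Gamma$ (with $o=e$) and on $T_d$.

\begin{lemma}\label{lem:path}
The pair $(\mb{x},\mb{x}^t)$ is a factor of iid and a self-joining of $\mb{x}$. Its law is weakly continuous in $t$. We have $\mb{x}^0=\mb{x}$, while $\mb{x}^1$ is independent of $\mb{x}$, so that
\[
 \PP\big(\mb{x}(o)\neq\mb{x}^1(o)\big)\geq1-\max_{a\in\A}\PP\big(\mb{x}(o)=a\big).
\]
\end{lemma}
\begin{proof}
Only continuity needs comment. It is clear if the rule depends on finitely many coordinates. A general rule agrees with such a rule outside an event of arbitrarily small probability, and this approximation is uniform in $t$ because $\omega^t$ has the same law as $\omega$.
\end{proof}

Let $s_1,\dots,s_D$ be a list of elements of $\Gamma$, with repetitions allowed, which is closed under inversion as a multiset. Let $\rho$ be the norm of $\frac1D\sum_js_j$ acting on $\ell^2(\Gamma)$. On functions of $\omega$ define $Tf(\omega)=\frac1D\sum_jf(s_j\omega)$. The following is well known; compare \cite{ln11}.

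\begin{lemma}\label{lem:spectral}
If $f,g$ are indicator functions of $\omega$ with means $a,b$, then
\[
 \abs[\big]{\EE[f\cdot T^mg]-ab}\leq\rho^m\sqrt{ab}\qquad(m\geq1).
\]
\end{lemma}
\begin{proof}
It suffices to show that the self-adjoint operator $T$ has norm at most $\rho$ on mean-zero functions. Let $u$ have mean zero and depend on the coordinates in a finite set $F$. Then $u(\omega)$ and $u(\gamma\omega)$ are independent unless $\gamma\in F^{-1}F$. Hence $\langle u,T^{2m}u\rangle\leq\abs F^2\rho^{2m}\norm u^2$ for all $m$, and the spectral measure of $u$ lies in $[-\rho,\rho]$. Such functions $u$ are dense.
\end{proof}

On a tree there is a sharper bound for small sets. The \emph{density} of an invariant random set is the probability that it contains $o$.

\begin{lemma}\label{lem:sparse}
For $d\geq3$ and $\eta>0$ there is $\delta>0$ such that every factor of iid set $U\subset T_d$ of density $p\leq\delta$ satisfies
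\[
 \EE\big[\1_{\{o\in U\}}\cdot\#\{v\sim o\st v\in U\}\big]\leq(2+\eta)p .
\]
\end{lemma}
\begin{proof}
We use the edge--vertex inequality (see \cite{bs18,chv20}): a finite-valued factor of iid on $T_d$ satisfies
$\frac d2\shent(\mb{x}(o),\mb{x}(v))\geq(d-1)\shent(\mb{x}(o))$ for $v\sim o$. Equivalently, the mutual information between neighbors is at most $\frac2d\shent(\mb{x}(o))$. Apply this to $\1_U$, and put $z=\PP(o,v\in U)$. By data processing the mutual information is at least $z\log(z/p^2)-z$. Therefore
\[
 dz\big(\log(z/p^2)-1\big)\leq2p\big(\log(1/p)+1\big).
\]
If $dz>(2+\eta)p$ and $p$ is small, the left side is at least $(2+\eta)p\,(\log(2/(dp))-1)$, which is larger than the right side.
\end{proof}

\subsection{Good models on unlabeled graphs}

All sequences of finite graphs have uniformly bounded degree. The \emph{$R$-statistics} of a vertex labeling of a finite graph is the law of the isomorphism class of the labeled radius-$R$ ball around a uniformly random vertex. An invariant process on $T_d$ has $R$-statistics defined at $o$.

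A sequence $(G_n)$ \emph{converges locally} to $T_d$ if, for each $R$, the proportion of vertices whose $R$-ball is isomorphic to that of $T_d$ tends to $1$. An $\Aut(T_d)$-invariant measure $\mu$ \emph{has good models} on $(G_n)$ if there are labelings of $G_n$ whose $R$-statistics converge to those of $\mu$ for every $R$.

The sequence \emph{converges local-globally to the Bernoulli graphing of $T_d$} if, for every $\A$ and $R$, the set of $R$-statistics of all $\A$-labelings of $G_n$ converges in Hausdorff distance to the closure of the set of $R$-statistics of $\A$-valued factors of iid \cite{hls14}. This implies local convergence to $T_d$.

\subsection{Glauber dynamics}

A finite-range interaction is given by a function $u\colon\A^\Gamma\to[0,1]$ of finitely many coordinates. The energy of $\mb{x}\in\A^V$ is $\sum_vu(\Pi_v^\sigma\mb{x})$, and the Gibbs measure at inverse temperature $\beta$ is proportional to the exponential of $-\beta$ times the energy. In Glauber dynamics each site has a rate-one Poisson clock. When the clock rings, the spin there is resampled from its conditional law under the Gibbs measure. A temperature schedule lets $\beta$ depend on time, in the same way for all $n$.

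\section{Random linear systems}\label{sec:linear}

Let $\FF$ be the field with $q$ elements, let $k,D$ be positive integers, and let $\theta\in(0,1]$. Let $H$ be a finite or countable loopless multigraph with degrees at most $D$. Declare each edge \emph{active} independently with probability $\theta$.

For each edge $\alpha$ and each endpoint $w$ of $\alpha$, let $\ell_{\alpha,w}$ be a random linear functional on $\FF^k$. We assume that the families $(\ell_{\alpha,w})_{\alpha\ni w}$ belonging to different vertices are independent of each other and of the set of active edges. We also assume that for every vertex $w$ and every nonzero vector of scalars $(c_\alpha)_{\alpha\ni w}$,
\begin{equation}\label{eq:spread}
 \PP\Big(\sum_{\alpha\ni w}c_\alpha\ell_{\alpha,w}=0\Big)\leq(q-1)^{-k},
\end{equation}
and that
\begin{equation}\label{eq:kappa}
 \kappa\coloneqq3D\,q^{D/2}(q-1)^{-k}<1 .
\end{equation}
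If $k>D/2$, then \eqref{eq:kappa} holds for all large $q$.

A \emph{section} is a map $\xi\colon V(H)\to\FF^k$ such that
\[
 \ell_{\alpha,w}(\xi(w))-\ell_{\alpha,w'}(\xi(w'))=0
 \quad\text{for every active edge $\alpha$ with endpoints }w,w' .
\]
The sections form a compact group $\calS(H)$. For a finite vertex set $U$, let $\calS_U(H)\subset(\FF^k)^U$ be the space of their restrictions to $U$. Let $H_R(U)$ be the subgraph induced on the vertices within distance $R$ of $U$, with the same functionals and active edges.

By compactness, $\calS_U(H)=\calS_U(H_R(U))$ for all sufficiently large $R$, depending on the functionals. So a linear functional on $(\FF^k)^U$ vanishes on $\calS_U(H)$ exactly when it is a finite linear combination of the active edge equations. We call such a combination a \emph{relation on $U$}. Its coefficients $(c_\alpha)$ satisfy
\begin{equation}\label{eq:cancel}
 \sum_{\alpha\ni w}\pm c_\alpha\ell_{\alpha,w}=0\qquad\text{for every }w\notin U,
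\end{equation}
where the signs come from a fixed orientation of the edges.

The following estimate does not involve the geometry of $H$.

\begin{prop}\label{prop:local}
For every $H$, $U$ and $R$,
\[
 \PP\big(\calS_U(H)\neq\calS_U(H_R(U))\big)\leq
 \varepsilon(\abs U,R)\coloneqq\abs U\,(q-1)^{k\abs U}\frac{\kappa^{R}}{1-\kappa}.
\]
\end{prop}
\begin{proof}
Condition on the set of active edges. If the two spaces differ, some relation on $U$ does not vanish on $\calS_U(H_R(U))$. Split the set of edges with $c_\alpha\neq0$ into connected components. Different components share no vertex, so each component is itself a relation on $U$. One of them does not vanish on $\calS_U(H_R(U))$. This component meets $U$, because otherwise its functional would be zero. It also contains an edge outside $H_R(U)$. Hence it has $m>R$ vertices.

We bound the expected number of such connected relations. There are at most $\abs U(3D)^m$ connected sets of $m$ vertices meeting $U$. Each spans at most $Dm/2$ edges, so there are at most $q^{Dm/2}$ choices of coefficients. Fix a choice in which each of the $m$ vertices meets an edge with nonzero coefficient. By \eqref{eq:spread} and independence, \eqref{eq:cancel} holds with probability at most $(q-1)^{-k(m-\abs U)}$. The expected number is therefore at most $\abs U(q-1)^{k\abs U}\sum_{m>R}\kappa^m$.
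\end{proof}

Now fix a positive integer $K$. Given the functionals and active edges, choose $K$ independent Haar-distributed sections $\xi^1,\dots,\xi^K$. For each vertex $w$ define the linear map
\[
 L_w\colon(\FF^k)^*\to\FF^K,\qquad L_w\ell=\big(\ell(\xi^1(w)),\dots,\ell(\xi^K(w))\big).
\]
Along each active edge $\alpha$ with endpoints $w,w'$ we have
\begin{equation}\label{eq:match}
 L_w\ell_{\alpha,w}=L_{w'}\ell_{\alpha,w'} .
\end{equation}
Write $L_U=(L_w)_{w\in U}$. Its law will always include the randomness of the functionals and active edges.

\begin{cor}\label{cor:local}
\begin{enumerate}
\item[(a)] Suppose an isomorphism $H_R(U)\to H'_R(U')$ takes $U$ to $U'$ and preserves the laws of the functionals. Then the laws of $L_U$ in $H$ and $L_{U'}$ in $H'$ are within $2\varepsilon(\abs U,R)$ in total variation.
\item[(b)] If $U_1,U_2\subset V(H)$ are at distance greater than $2R+1$, the law of $(L_{U_1},L_{U_2})$ is within $3\varepsilon(\abs{U_1}+\abs{U_2},R)$ of the product of its marginals.
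\end{enumerate}
\end{cor}
\begin{proof}
The restrictions of $\xi^1,\dots,\xi^K$ to $U$ are independent and uniform on $\calS_U(H)$. By Proposition \ref{prop:local}, replacing $H$ by $H_R(U)$ changes the law of $L_U$ by at most $\varepsilon(\abs U,R)$. This gives (a). In (b), the graph $H_R(U_1\cup U_2)$ is the disjoint union of $H_R(U_1)$ and $H_R(U_2)$, and on this union the two families are independent.
\end{proof}

\section{Universal measures on nonamenable groups}\label{sec:groups}

\subsection{The construction}

Let $\Gamma$ be nonamenable. By Kesten's theorem \cite{kes59}, some finite symmetric subset has an averaging operator of norm less than $1$ on $\ell^2(\Gamma)$. Listing all words of a large fixed length in that subset, and repeating the list four times, we get a symmetric list $s_1,\dots,s_D$ with $4\mid D$ and $\rho\leq1/8$. Put $k=3D/4$ and $\theta=1$. Choose a prime $q>D$ for which \eqref{eq:kappa} holds. The parameter $K$ will be chosen last.

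Let $H$ be the bipartite multigraph on $\Gamma\times\{0,1\}$ with an edge of \emph{index} $j$ from $(\gamma,0)$ to $(s_j\gamma,1)$, for each $\gamma$ and $j$. Each vertex meets one edge of each index. Since $\rho\leq1/8$, a set of $m_0$ vertices on one side and $m_1$ on the other spans at most
\begin{equation}\label{eq:edges}
 \frac D8\sqrt{m_0m_1}\leq\frac D{16}(m_0+m_1)
\end{equation}
edges.

Fix $a_1,\dots,a_D\in(\FF^k)^*$ such that any $k$ of them are linearly independent. For example, take the vectors $(1,j,\dots,j^{k-1})$. If $\alpha$ has index $j$, set
\[
 \ell_{\alpha,w}=g_{\alpha,w}\,a_j ,
\]
where the $g_{\alpha,w}$ are independent and uniform in $\FF\setminus\{0\}$. Condition \eqref{eq:spread} holds. Indeed, a nontrivial combination of at most $k$ of these functionals never vanishes. In a longer combination, condition on all but $k$ of the multipliers involved; vanishing then determines the remaining $k$.

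For $y\in\FF^K$ let $[y]$ be its span, a subspace of dimension at most one. Let $\A$ be the set of $D$-tuples of such subspaces, and define $\mu$ to be the law of
\[
 \mb{x}(\gamma)=\big([L_{(\gamma,0)}a_1],\dots,[L_{(\gamma,0)}a_D]\big),\qquad\gamma\in\Gamma .
\]
Right multiplication acts on $H$ and preserves indices, so $\mu$ is invariant. By Corollary \ref{cor:local}(b), it is mixing.

For any $\mb{x}\in\A^\Gamma$, think of $\mb{x}(\gamma)_j$ as a label on the edge of index $j$ at $(\gamma,0)$. The tuple of labels seen from $(\gamma,1)$ is then
\[
 \bar{\mb{x}}(\gamma)=\big(\mb{x}(s_1^{-1}\gamma)_1,\dots,\mb{x}(s_D^{-1}\gamma)_D\big).
\]
Under $\mu$, equation \eqref{eq:match} gives $\bar{\mb{x}}(\gamma)=([L_{(\gamma,1)}a_j])_{j\leq D}$, because the multipliers do not affect spans.

\subsection{Good models}

\begin{prop}\label{prop:models}
For every sofic approximation and every neighborhood $\calO\ni\mu$,
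\[
 \abs{\Omega(\sigma_n,\calO)}\geq\tfrac12\,q^{(K/2-1)D\abs{V_n}}\qquad\text{for all large }n .
\]
\end{prop}
\begin{proof}
Let $H^n$ be the bipartite multigraph on $V_n\times\{0,1\}$ with an edge of index $j$ from $(v,0)$ to $(\sigma_n^{s_j}v,1)$. Carry out the same construction on $H^n$ to get a random labeling $\mb{x}_n\in\A^{V_n}$.

Let $f\colon\A^\Gamma\to[0,1]$ depend on the coordinates in a finite set $F$. Put $U=F\times\{0\}$ and $U_v=\{(\sigma_n^\gamma v,0)\st\gamma\in F\}$, and fix $R$. For all but $o(\abs{V_n})$ vertices $v$, the map $(\gamma,i)\mapsto(\sigma_n^\gamma v,i)$ is an index-preserving isomorphism from $H_R(U)$ to $H^n_R(U_v)$. For all but $O(\abs{V_n})$ pairs $v,v'$, the sets $U_v$ and $U_{v'}$ are at distance greater than $2R+1$. Apply Corollary \ref{cor:local}, let $n\to\infty$, and then let $R\to\infty$. The mean of $\int f\,dP^{\sigma_n}_{\mb{x}_n}$ tends to $\int f\,d\mu$, and its variance tends to zero. Hence $\mb{x}_n\in\Omega(\sigma_n,\calO)$ with probability tending to $1$.

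It remains to bound the probability of a single labeling. Condition on the functionals. There are $2k\abs{V_n}$ unknowns and $D\abs{V_n}$ equations, so $\calS(H^n)$ has dimension at least $D\abs{V_n}/2$. The labeling determines each of the $D\abs{V_n}$ edge vectors in \eqref{eq:match} up to a nonzero scalar. These vectors determine the $K$ sections, since the functionals at a vertex span $(\FF^k)^*$. So each labeling has probability at most $q^{D\abs{V_n}-KD\abs{V_n}/2}$, and the bound follows.
\end{proof}

\subsection{A local test}

Let $\calC\subset\A$ consist of the tuples $([La_j])_{j\leq D}$ with $L\colon(\FF^k)^*\to\FF^K$ linear and injective. The definition of $\calC$ does not involve the random multipliers.

\begin{lemma}\label{lem:distance}
Distinct elements of $\calC$ differ in at least $D/4$ coordinates.
\end{lemma}
\begin{proof}
Suppose the tuples given by $L$ and $L'$ agree on a set $J$ of $k+1$ indices. Then $La_j=c_jL'a_j$ for $j\in J$, with $c_j\neq0$. Up to scaling, the $a_j$ with $j\in J$ satisfy exactly one linear dependence $\sum_Jb_ja_j=0$, and every $b_j$ is nonzero. Applying $L$ and using injectivity of $L'$ gives $\sum_Jb_jc_ja_j=0$. Thus $c_j$ is constant on $J$. So $L$ is a multiple of $L'$, and the tuples are equal. Distinct tuples therefore differ in at least $D-k$ places.
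\end{proof}

Define the \emph{defect} event
\[
 B=\big\{\mb{x}\st\mb{x}(e)\notin\calC,\ \text{ or }\ \bar{\mb{x}}(s_1)\notin\calC,\ \text{ or }\ \mb{x}(e)=\bar{\mb{x}}(s_1)\big\}.
\]
The last alternative is there to exclude constant labelings.

\begin{lemma}\label{lem:mudefect}
$\mu(B)\leq q^{2k-K}$.
\end{lemma}
\begin{proof}
Let $w=(e,0)$, $w'=(s_1,1)$ and $U=\{w,w'\}$. Consider a relation on $U$, and suppose its edges with nonzero coefficient meet $m\geq1$ vertices outside $U$. By \eqref{eq:cancel}, each of these vertices meets at least $k+1$ such edges. Then \eqref{eq:edges} gives
\[
 m(k+1)\leq\frac D8(m+2)\leq\frac{3Dm}8,
\]
which is false. So every relation on $U$ uses only edges joining $w$ to $w'$. There are at most $D/8$ of these, by \eqref{eq:edges}, and so their functionals are independent at either endpoint.

It follows that $\dim\calS_U(H)\geq2k-D/8>k$. It also follows that no nonzero relation is supported on one vertex, so $\calS_U(H)$ projects onto $\FF^k$ at each of $w,w'$.

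The restrictions of the $K$ sections span $\calS_U(H)$ except with probability at most $q^{2k-K}$, by a union bound over nonzero functionals on this space. When they span, $L_w$ and $L_{w'}$ are injective, and $\im L_w+\im L_{w'}$ has dimension $\dim\calS_U(H)>k$. The two tuples then lie in $\calC$ and span different subspaces.
\end{proof}

In contrast, factors of iid have a density of defects which does not decrease with $K$.

\begin{prop}\label{prop:iiddefect}
Every factor of iid $\nu\in\Prob^\Gamma(\A^\Gamma)$ satisfies $\nu(B)\geq\frac1{64D}$.
\end{prop}
\begin{proof}
Let $\mb{x}$ have law $\nu$, and write $\zeta=\nu(B)$. We may assume $\zeta\leq1/2$. Take the path $(\mb{x},\mb{x}^t)$ of Lemma \ref{lem:path} and put
\[
 f(\gamma)=\1\{\mb{x}(\gamma)\neq\mb{x}^t(\gamma)\},\qquad
 g(\gamma)=\1\{\bar{\mb{x}}(\gamma)\neq\bar{\mb{x}}^t(\gamma)\}.
\]
Let $a=\EE f(e)$, $b=\EE g(e)$ and $z(t)=a+b$.

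We first bound $\zeta$ in terms of $z(t)$. By invariance,
\[
 I\coloneqq\EE\Big[f(e)\,\frac1D\sum_jg(s_j)\Big]=\EE\Big[g(e)\,\frac1D\sum_jf(s_j^{-1})\Big].
\]
Suppose $f(e)=1$ and both $\mb{x}(e)$ and $\mb{x}^t(e)$ belong to $\calC$. These tuples differ in at least $D/4$ coordinates $j$, by Lemma \ref{lem:distance}, and $g(s_j)=1$ for each such $j$. Hence $I\geq\frac14(a-2\zeta)$. The second expression for $I$ gives $I\geq\frac14(b-2\zeta)$ in the same way. Since the pair is a factor of iid, Lemma \ref{lem:spectral} gives $I\leq ab+\frac18\sqrt{ab}$. Adding,
\[
 \frac{z(t)}4-\zeta\leq2ab+\frac14\sqrt{ab}\leq\frac{z(t)^2}2+\frac{z(t)}8 .
\]
In particular,
\begin{equation}\label{eq:gap}
 z(t)\leq\tfrac18\quad\Longrightarrow\quad\zeta\geq\frac{z(t)}{16}.
\end{equation}

Next we show that $z(1)$ is not small. Let $\tau$ be a most likely value of $\mb{x}(e)$. By Lemma \ref{lem:path}, $\PP(\mb{x}(e)\neq\tau)\leq z(1)$. If $\mb{x}$ equals $\tau$ at $e$ and at all the sites $s_j^{-1}s_1$, then $\mb{x}(e)=\bar{\mb{x}}(s_1)$, which is a defect. So $\frac12\geq\zeta\geq1-(D+1)z(1)$, and $z(1)\geq\frac1{4D}$.

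The function $z$ is continuous and $z(0)=0$. Choose $t$ with $z(t)=\frac1{4D}\leq\frac18$ and apply \eqref{eq:gap}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

Choose $m$ with $64D\cdot64^{-m}\leq\varepsilon$. Let $E$ be the set of $\mb{x}$ such that $\gamma\mb{x}\notin B$ whenever $\gamma$ is a product of $m$ elements of the list $s_1,\dots,s_D$.

Let $\nu$ be a factor of iid. Viewed as functions of the iid labels, $\1_E\cdot T^m\1_B=0$. Lemma \ref{lem:spectral} gives $\nu(E)\nu(B)\leq8^{-m}\sqrt{\nu(E)\nu(B)}$. Together with Proposition \ref{prop:iiddefect}, this yields
\[
 \nu(E)\leq64^{-m}/\nu(B)\leq\varepsilon .
\]
None of $D,k,q,m$ depends on $K$. Choose $K\geq4$ with $D^mq^{2k-K}\leq\varepsilon$. Then $\mu(E)\geq1-\varepsilon$ by Lemma \ref{lem:mudefect}, which proves (b). Part (a) is Proposition \ref{prop:models}, with $h=\frac12D\log q$. \qed

\begin{proof}[Proof of Corollary \ref{cor:amenable}]
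For an infinite amenable group, every invariant measure is a weak limit of factors of iid. This is the standard consequence of the Ornstein--Weiss Rokhlin lemma that every action is weakly contained in every free action; see \cite{bk20}. So (i) implies (ii), and (ii) clearly implies (iii). If $\Gamma$ is nonamenable, apply Theorem \ref{thm:A} with $\varepsilon<1/2$. Since $E$ is clopen, the universal measure $\mu$ is not a weak limit of factors of iid.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:glauber}]
Take $u=1-\1_E$. By Theorem \ref{thm:A}, the minimum energy per site is at most $\varepsilon+o(1)$. The Gibbs variational principle bounds the mean energy per site by this minimum plus $\beta^{-1}\log\abs\A$. This proves (i) with $\beta_0=\varepsilon^{-1}\log\abs\A$.

For (ii), build the dynamics from independent initial spins, clocks and uniform update variables. Each update reads a bounded number of nearby sites. So at a fixed time the spin at a site is determined by this randomness within distance $R$, outside an event whose probability tends to zero as $R\to\infty$, uniformly in $n$. The dynamics on $\Gamma$ at that time is therefore a factor of iid $\nu$, and the expected empirical distributions of the finite dynamics converge to $\nu$. Its energy per site is $1-\nu(E)\geq1-\varepsilon$.
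\end{proof}

\section{A universal Gibbs measure on the tree}\label{sec:gibbs}

The last construction used edge indices, which an $\Aut(T_d)$-invariant process cannot refer to. On a tree we can use the absence of cycles instead.

Fix $d\geq7$. Apply Section \ref{sec:linear} with $D=d$ and $k=\lfloor d/2\rfloor+1$, so that
\[
 k>d/2\qquad\text{and}\qquad d-k\geq3 .
\]
Let all the $\ell_{\alpha,w}$ be independent and uniform among the nonzero functionals. Then \eqref{eq:spread} holds, because the probability there is at most $(q^k-1)^{-1}$. Take $q$ large enough for \eqref{eq:kappa}, and take $K\geq k$ and $\theta<1$. Label each vertex by the subspace
\[
 W_w=\im L_w\subset\FF^K .
\]
The alphabet $\A$ is now the set of subspaces of $\FF^K$ of dimension at most $k$. Let $\mu$ be the law of this labeling when $H=T_d$.

\begin{lemma}\label{lem:markov}
The measure $\mu$ is a stationary reversible Markov chain with strictly positive transition probabilities.
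\end{lemma}
\begin{proof}
On a tree a Haar section can be sampled outward from the root. The value at the root is uniform. The value at a child is uniform among the $q^{k-1}$ solutions of the edge equation if the edge is active, and uniform in $\FF^k$ otherwise.

Let $\pi$ be the law of the span of $k$ independent uniform vectors in $\FF^K$. It gives positive mass to every element of $\A$, and $W_o$ has law $\pi$. Across an inactive edge, the child has an independent label with law $\pi$. Across an active edge $\alpha$ from $w$, the child's label is the span of $y=L_w\ell_{\alpha,w}$ and $k-1$ new uniform vectors.

Given everything sampled so far, the functionals at $w$ on the edges to its children are independent and uniform. So the corresponding vectors $y$ are iid, with a law depending on $L_w$ only through its image. This is the Markov property. The construction is invariant under $\Aut(T_d)$, which gives stationarity and reversibility. Finally, each transition probability into $W$ is at least $(1-\theta)\pi(W)$.
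\end{proof}

Given any $\A$-labeling of $T_d$, call a vertex $w$ with neighbors $v_1,\dots,v_d$ \emph{generic} if:
\begin{enumerate}
\item $W_w$ and all the $W_{v_i}$ have dimension $k$;
\item each $P_i=W_w\cap W_{v_i}$ is a line, and any $k$ of these lines span $W_w$;
\item $W_w+\sum_iW_{v_i}$ has dimension $k+d(k-1)$.
\end{enumerate}

\begin{lemma}\label{lem:generic}
We have
\[
 \mu(o\text{ is not generic})\leq d(1-\theta)+\binom dk\frac1{q-1}+q^{k+d(k-1)-K}.
\]
\end{lemma}
\begin{proof}
Use the sampling procedure above. The root is generic if its edges are all active, any $k$ of the functionals at $o$ are independent, and the $k+d(k-1)$ uniform vectors used at $o$ and its neighbors are linearly independent. The three terms bound the probabilities that these conditions fail.
\end{proof}

\begin{lemma}\label{lem:determine}
If $w$ is generic in two labelings which agree at $k+1$ of its neighbors, then they agree at $w$.
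\end{lemma}
\begin{proof}
Let $J$ index those neighbors. In either labeling, consider the kernel of the addition map
\[
 \bigoplus_{i\in J}W_{v_i}\to\FF^K .
\]
By conditions 1--3, the images of the $W_{v_i}$ in $\FF^K/W_w$ are linearly independent subspaces. So an element $(y_i)_{i\in J}$ of the kernel has $y_i\in P_i$ for all $i$. By condition 2, the kernel is one-dimensional, and a nonzero element has all its components nonzero. These components span $W_w$. Thus $W_w$ is recovered from $(W_{v_i})_{i\in J}$ by the same recipe in both labelings.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

Let $(G_n)$ converge locally to $T_d$. Delete all loops, and all edges at vertices of degree greater than $d$. This changes the $R$-balls of a vanishing proportion of vertices, for each $R$. Run the construction on the remaining graph. Every graph isomorphism preserves the laws of the functionals. So Corollary \ref{cor:local} applies as in Proposition \ref{prop:models}: the frequency of each labeled ball has mean tending to its $\mu$-probability and variance tending to zero. Hence $\mu$ has good models on $(G_n)$.

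Let $\delta\leq1/4$ be given by Lemma \ref{lem:sparse} with $\eta=1/2$. It depends only on $d$. Let $\mb{x}$ be any $\A$-valued factor of iid, and let $\zeta$ be the probability that $o$ is not generic. We claim that
\begin{equation}\label{eq:treegap}
 \zeta\geq\delta/12 .
\end{equation}
We may assume $\zeta\leq1/2$. A generic vertex has a different label from its neighbors. So the most likely label has probability at most $3/4$, since otherwise two neighbors would agree with probability greater than $1/2$. By Lemma \ref{lem:path}, there is $t$ for which the set $U=\{v\st\mb{x}(v)\neq\mb{x}^t(v)\}$ has density exactly $\delta$.

By Lemma \ref{lem:determine}, a vertex of $U$ which is generic in both labelings has at least $d-k\geq3$ neighbors in $U$. Lemma \ref{lem:sparse} now gives $3(\delta-2\zeta)\leq\frac52\delta$, which is \eqref{eq:treegap}.

Choose $q$ large, then $K$ large and $\theta<1$ close to $1$, so that the bound in Lemma \ref{lem:generic} is less than $\delta/12$. Genericity depends on finitely many coordinates. Therefore $\mu$ is not a weak limit of factors of iid. \qed

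\section{Local-global limits}\label{sec:localglobal}

For $d\geq7$, Theorem \ref{thm:C} follows from Theorem \ref{thm:B}. We give a separate proof for all $d\geq3$, which uses only two labels. For a labeling $\mb{x}$ of a graph by $\FF_2$, define
\[
 (N\mb{x})(v)=\mb{x}(v)+\sum_{w\sim v}\mb{x}(w)\pmod2 .
\]

\begin{lemma}\label{lem:parity}
There is $c=c(d)>0$ such that every $\FF_2$-valued factor of iid $\mb{x}$ on $T_d$, with $p=\PP(\mb{x}(o)=1)$, satisfies
\[
 \PP\big((N\mb{x})(o)\neq b\big)\geq c\,p(1-p)\qquad\text{for both }b\in\FF_2 .
\]
\end{lemma}
\begin{proof}
We first show that there is $\delta_0\in(0,1/2]$ such that any factor of iid set $U$ of density $z\leq\delta_0$ satisfies
\begin{equation}\label{eq:unique}
 \PP\big((N\1_U)(o)=1\big)\geq z/2 .
\end{equation}
Let $U'$ be the set of vertices outside $U$ with at least two neighbors in $U$, and let $z'$ be its density. Let $m_0,m_1,m_2$ be the expected numbers, per vertex, of edges inside $U$, from $U$ to the complement of $U\cup U'$, and from $U$ to $U'$. Then
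\[
 dz=2m_0+m_1+m_2,\qquad 2z'\leq m_2,\qquad z+z'\leq(d+1)z .
\]
Apply Lemma \ref{lem:sparse} to $U\cup U'$ with $\eta=\frac1{2(d+1)}$. For small $z$ it gives
\[
 2(m_0+m_2)\leq(2+\eta)(z+z')\leq2z+m_2+z/2 .
\]
Hence $m_1\geq(d-\frac52)z\geq z/2$. But $m_1$ is the density of the vertices outside $U$ with exactly one neighbor in $U$, and $N\1_U=1$ at these vertices. This proves \eqref{eq:unique}.

The support of $\mb{x}+\mb{x}^t$ has density varying continuously from $0$ to $2p(1-p)$, by Lemma \ref{lem:path}. Choose $t$ so that the density is $z=\min\{\delta_0,2p(1-p)\}\geq4\delta_0p(1-p)$. If $N(\mb{x}+\mb{x}^t)$ is nonzero at $o$, then one of $N\mb{x}$ and $N\mb{x}^t$ differs from $b$ there. So \eqref{eq:unique} gives $2\PP((N\mb{x})(o)\neq b)\geq z/2$, and we may take $c=\delta_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}

Suppose $(G_n)$ converges local-globally to the Bernoulli graphing of $T_d$. We may take the graphs to be simple, since removing loops and repeated edges affects a vanishing proportion of the balls of any fixed radius. Write $n$ for the number of vertices, which tends to infinity, and $\abs{\mb{x}}$ for the size of the support of $\mb{x}$. The $1$-statistics of every $\FF_2$-labeling of $G_n$ are within $o(1)$ of those of a factor of iid, uniformly in the labeling.

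\medskip\noindent\emph{Odd $d$.}
On every finite simple graph the equation $N\mb{x}=\1$ has a solution. This is Sutner's theorem on the game Lights Out \cite{sut89}. For the proof, note that $N$ is symmetric with unit diagonal. So $\mb{y}\cdot\1=\mb{y}\cdot N\mb{y}=0$ for all $\mb{y}\in\ker N$, which puts $\1$ in the image of $N$.

On the other hand, $d+1$ is even, so $N\mb{x}$ vanishes at any vertex whose closed neighborhood has a constant label. A factor of iid therefore has
\[
 \PP\big((N\mb{x})(o)\neq1\big)\geq\max\big\{c\,p(1-p),\ 1-(d+1)\min(p,1-p)\big\}.
\]
The right side is bounded away from zero for $p\in[0,1]$. This is a contradiction.

\medskip\noindent\emph{Even $d$.}
Now $N\mb{x}=1$ at a vertex whose closed neighborhood is labeled entirely by $1$. For a factor of iid with $p\geq1-\frac1{2(d+1)}$, this has probability at least $1/2$. For smaller $p$ we use Lemma \ref{lem:parity} with $b=0$. In both cases $\PP((N\mb{x})(o)=1)\geq c'p$, for some $c'=c'(d)>0$. Hence, uniformly over labelings of $G_n$,
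\begin{equation}\label{eq:injective}
 \abs{N\mb{x}}\geq c'\abs{\mb{x}}-o(n).
\end{equation}
A subspace of $\FF_2^n$ of dimension $m$ contains a vector with at least $m$ nonzero coordinates. So \eqref{eq:injective} implies $\dim\ker N=o(n)$. Since $N$ is a square matrix, its image has codimension $o(n)$. Thus any vector can be moved into the image by changing $o(n)$ coordinates.

Fix an integer $R$ with $\lfloor R/2\rfloor>1/c'$. Among vertices whose $(R+1)$-ball is isomorphic to that of $T_d$, take a maximal set $\Lambda$ with mutual distances greater than $2R+2$. Then $\abs\Lambda\geq c_Rn$ for some $c_R>0$. Choose $\mb{x}$ such that $N\mb{x}=\1_\Lambda$ outside $o(n)$ vertices. For all but $o(n)$ of the vertices $v\in\Lambda$, we have $N\mb{x}=\1_{\{v\}}$ throughout the $R$-ball around $v$.

For such $v$ and $1\leq j<R$, the labeling $\mb{x}$ cannot vanish on both spheres of radii $j$ and $j+1$ around $v$. If it did, its restriction to the ball of radius $j-1$ would give a finitely supported $\mb{y}$ on $T_d$ with $N\mb{y}=\1_{\{o\}}$. This is impossible: $\mb{y}$ would be nonzero, and $N\mb{y}$ equals $1$ at the children of a point of its support farthest from $o$.

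The balls are disjoint, so
\[
 \abs{\mb{x}}\geq\lfloor R/2\rfloor\abs\Lambda-o(n),\qquad\text{while}\qquad\abs{N\mb{x}}\leq\abs\Lambda+o(n).
\]
This contradicts \eqref{eq:injective}. \qed

\end{document}
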